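\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{On the Instability of Plane Waves of Arbitrary Amplitude in Stratified and Rotating Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every plane internal gravity wave, every plane inertial wave and every barotropic Rossby wave in an inviscid fluid is unstable, whatever its amplitude. The instability is both spectral and nonlinear in the energy norm. When stratification and rotation act together, the same holds for every wave whose wave vector is neither horizontal nor vertical, and we show that this restriction cannot be removed. The proofs adapt the two-mode reduction from Veliev's study of the non-self-adjoint Mathieu-Hill operator.

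Key Words: Internal gravity wave, Rossby wave, Spectral instability, Nonlinear instability.

AMS Mathematics Subject Classification: 76E20, 35Q35, 34L05.
\end{abstract}

\section{Introduction}

Let $N\geq0$ be the buoyancy frequency and $f\geq0$ the Coriolis parameter of an inviscid fluid obeying the Boussinesq equations
\begin{equation}
\partial_tv+v\cdot\nabla v+fe_3\times v+\nabla p=N\vartheta e_3,\quad
\partial_t\vartheta+v\cdot\nabla\vartheta=-Nv_3,\quad \dv v=0. \tag{1}
\end{equation}
Let $k=(k_1,0,k_3)$ and suppose that $\omega=(N^2k_1^2+f^2k_3^2)^{1/2}/|k|$ is positive. The sinusoidal plane wave with wave vector $k$ and frequency $\omega$ solves (1) exactly, at any amplitude. It is called an internal gravity wave if $f=0$ and an inertial wave if $N=0$. Similarly, the Rossby wave with wave vector $k=(k_1,k_2)$ and frequency $\omega=-\beta k_1/|k|^2>0$ is an exact solution of the $\beta$-plane equation
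\begin{equation}
\partial_tq+u\cdot\nabla q+\beta\partial_1\psi=0,\quad q=\Delta\psi,\quad u=(-\partial_2\psi,\partial_1\psi). \tag{2}
\end{equation}
This paper is concerned with the question whether these waves are unstable at every amplitude. In Section 3 the linearized equations are reduced to band matrices. Section 4 proves spectral instability, Section 5 exhibits exceptional stable waves, and Section 6 proves nonlinear instability.

An affirmative answer has been expected since the 1970s. For weak waves it is suggested by the resonant triad criterion of Hasselmann [11]. For internal waves of finite amplitude it was put forward by Mied [19] and Drazin [5] on the basis of expansions and numerical Floquet theory; see also [13] and the review [3]. For waves in rotating fluids there is numerical evidence from the short-wave equations [15, 20], and formal long-wave theories were developed in [21, 12]. For Rossby waves the question goes back to Lorenz [16] and Gill [9], who used truncations and limiting cases; see also [14]. The closest rigorous result is due to Bianchini, Maspero and Pasquali [2], who proved spectral instability of two-dimensional internal gravity waves of sufficiently small amplitude. We know of no earlier proof covering all amplitudes for any of the three families.

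Our method comes from a different subject. Veliev [22] decided when the Hill operator with a complex potential consisting of the two harmonics $e^{\pm2\pi ix}$ is asymptotically spectral. He eliminates all Fourier modes except two resonant ones and obtains a quadratic equation whose discriminant is the square of a detuning plus the product $BB'$ of two couplings. Two features of his argument matter here. First, $B$ and $B'$ are given to leading order by the shortest chain joining the two modes, and this holds for a potential of any size, because the small parameter is not the size of the potential. Second, the reduction is uniform in the quasimomentum, which can therefore be placed in the very narrow window where the detuning does not dominate $BB'$. Products over shortest chains also appear in [4], and in [1] for Stokes waves of small amplitude.

A plane wave also has only two harmonics. We take as the small parameter the wave number $\alpha$ of the perturbation along the wave crests, and we find resonances that persist as $\alpha\rightarrow0$. At these resonances the couplings can be computed for any amplitude.

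To state the results we normalize the equations. For solutions of (1) independent of $x_2$ put $u=(v_1,v_3)$, $r=(v_2,\vartheta)$ and $R=\operatorname{diag}(f,N)$. Then (1) becomes the planar system
\begin{equation}
\partial_tu+u\cdot\nabla u+\nabla p=Rr,\quad \partial_tr+u\cdot\nabla r=-Ru,\quad \dv u=0. \tag{3}
\end{equation}
Choose coordinates $(x,y)$ with unit vectors $e_1$ along $(k_3,-k_1)$ and $e_2$ along $(k_1,k_3)$, and express $u$, $r$ and $R$ in this basis. Take $1/|k|$ and $1/\omega$ as units of length and time. Then (3) keeps its form, $R$ is symmetric, and
\begin{equation}
M:=R^2=\begin{pmatrix}1&m\\ m&\ell\end{pmatrix},\quad
m=\frac{(f^2-N^2)k_1k_3}{\omega^2|k|^2},\quad
\ell=\frac{f^2k_1^2+N^2k_3^2}{\omega^2|k|^2}. \tag{4}
\end{equation}
With $U(y)=2a\cos y$, the plane wave of amplitude $a>0$ is
\begin{equation}
u=U(y-t)e_1,\quad r=2a\sin(y-t)Re_1,\quad p=-mU(y-t). \tag{5}
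\end{equation}
In the same way (2) and the Rossby wave take the form
\begin{equation}
\partial_tq+u\cdot\nabla q=\psi_y+m\psi_x,\qquad \psi=-2a\sin(y-t), \tag{6}
\end{equation}
where now $|m|=|k_2/k_1|$. The velocity of this wave is again $U(y-t)e_1$. From now on we work in the frame of the wave and write $y$ for $y-t$.

\begin{definition}
A normal mode is a nonzero smooth solution of the linearized equations all of whose components, including the pressure, have the form
\begin{equation}
e^{\lambda t+i\alpha x+i\mu y}\phi(y),\qquad \alpha,\mu\in\mathbb{R},\quad \phi(y+2\pi)=\phi(y). \tag{7}
\end{equation}
The wave is spectrally unstable if it has a normal mode with $\re\lambda>0$, and spectrally stable otherwise.
\end{definition}

\begin{definition}
The wave is nonlinearly unstable if there are a rectangular torus $\mathbb{T}$ on which it is defined, a smooth perturbation $w^0$ and constants $c,C>0$ with the following property. For every small $\delta>0$, the solution that initially differs from the wave by $\delta w^0$ stays smooth up to a time $T_\delta\leq C|\ln\delta|$, and at that time its velocity is at $L_2(\mathbb{T})$-distance at least $c$ from every field independent of $x$.
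\end{definition}

In particular, such a solution moves away from all translates of the wave. The main results are as follows. The constants in $O(\alpha)$ may depend on the wave and on $n$.

\begin{theorem}
(Main Result for the Boussinesq Equations) Suppose that $k_1k_3\neq0$ or $fN(N-f)=0$. Then the wave (5) is spectrally unstable for every $a>0$. If $m\neq0$, then for every small $\alpha>0$ it has a normal mode with
\begin{equation}
\mu=\frac{\ell-1}{2m}\alpha+O(\alpha^2),\quad \im\lambda=1+O(\alpha),\quad
\re\lambda=\frac{m^2a^2\alpha^2(1+O(\alpha))}{\sqrt{4m^2+(\ell-1)^2}}. \tag{8}
\end{equation}
\end{theorem}

The hypothesis of Theorem 1 cannot be dropped.

\begin{theorem}
There is an absolute constant $\varepsilon_0>0$ such that the wave (5) is spectrally stable if $k_1k_3=0$, $0<|\ell-1|<\varepsilon_0$ and $a\leq(\ell-1)^2$. If moreover $k_1=0$, there are no growing normal modes depending on $x_2$ either.
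\end{theorem}

For Rossby waves there is an instability at every order $n\geq2$ of resonance.

\begin{theorem}
(Main Result for Rossby Waves) Let $a>0$, $m\in\mathbb{R}$ and let $n\geq2$ be an integer. For every small $\alpha>0$ the wave (6) has a normal mode with
\begin{equation}
\im\lambda=n-\frac1n+O(\alpha),\quad
\re\lambda=\frac{na^n\sigma_n(\alpha)(1+O(\alpha))}{2\sqrt{(n^2-1)(1+m^2)}}\prod_{j=2}^{n-1}\frac{1}{j+1/n}, \tag{9}
\end{equation}
where $\sigma_n(\alpha)=2|m|\alpha^n$ if $m\neq0$ and $\sigma_n(\alpha)=(2n-1-2/n)\alpha^{n+1}$ if $m=0$. Thus every Rossby wave is spectrally unstable, and its unstable eigenvalues form an unbounded set.
\end{theorem}

\begin{theorem}
Every spectrally unstable wave (5) or (6) is nonlinearly unstable.
\end{theorem}

\begin{corollary}
Every internal gravity wave of the two-dimensional Boussinesq system, every inertial wave of the rotating Euler equations and every Rossby wave of (2) is spectrally and nonlinearly unstable, at every nonzero amplitude.
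\end{corollary}

We do not claim that (8) and (9) are the largest growth rates. The only waves (5) outside Theorem 1 are those with $k_1k_3=0$ and $fN(N-f)\neq0$. Theorem 2 covers some of them, and we do not classify the rest.

\section{Preliminary Facts}

Here we collect the standard facts used below.

\textbf{Elimination of modes.} Let $P=(P_{jk})_{j,k\in\mathbb{Z}}$ be a matrix depending on parameters. Suppose that, after division of the $j$-th row by $(1+|j|)^d$, it is a bounded operator in $l_2$, holomorphic in the parameters. Let $I\subset\mathbb{Z}$ be finite, and let $P^\circ$ be obtained from $P$ by deleting the rows and columns with index in $I$. If the normalized $P^\circ$ is invertible at some point, then it is invertible nearby. There $P$ has a nonzero null vector in $l_2$ if and only if the holomorphic \textit{reduced matrix}
\begin{equation}
\Big(P_{jk}-\sum_{p,q\notin I}P_{jp}\big((P^\circ)^{-1}\big)_{pq}P_{qk}\Big)_{j,k\in I} \tag{10}
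\end{equation}
is singular. This is seen by solving the equations with index outside $I$ and substituting into the others. For $I=\{0,n\}$ we denote the entries of (10) with indices $00$, $nn$, $0n$, $n0$ by $A$, $A'$, $B$, $B'$. The condition is then
\begin{equation}
AA'=BB', \tag{11}
\end{equation}
which is the analogue of Theorem 5 of [22].

\textbf{Carleman's inequality} ([6], Section XI.6). \textit{Let $X$ be a Hilbert-Schmidt operator. Then $1-X$ is invertible if and only if $\det_2(1-X)\neq0$, and}
\begin{equation}
|{\det}_2(1-X)|\leq e^{\|X\|_{HS}^2/2},\quad
|{\det}_2(1-X)|\,\|(1-X)^{-1}\|\leq e^{(1+\|X\|_{HS}^2)/2}. \tag{12}
\end{equation}
The determinant is holomorphic in $X$ and tends to $1$ as $\|X\|_{HS}\rightarrow0$.

\textbf{The Gearhart-Pr\"uss theorem} ([7], Theorem V.1.11). \textit{If $L$ generates a strongly continuous semigroup in a Hilbert space, and its resolvent exists and is bounded on the half-plane $\re\lambda\geq\Lambda'$, then $\|e^{tL}\|\leq Ce^{\Lambda't}$ for $t\geq0$.}

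\textbf{Energy estimates} ([17], Chapter 3). Let $\|\cdot\|_s$ and $(\cdot,\cdot)_s$ be the norm and inner product of $H^s(\mathbb{T})$. If $\dv u=0$ and $s\geq2$, then
\begin{equation}
\|u\cdot\nabla w\|_s\leq C_s\|u\|_s\|w\|_{s+1},\qquad |(u\cdot\nabla w,w)_3|\leq C\|u\|_3\|w\|_3^2. \tag{13}
\end{equation}
By the usual energy method, (3) and (6) have a unique local smooth solution for smooth periodic data, and it continues as long as its $H^3$ norm is bounded. For (6) the unknown is $q$.

\section{On the Linearized Operators}

Fix $\alpha$ and $\mu$ in (7) and omit the factor $e^{\lambda t+i\alpha x}$. We use the notation
\[
\lambda=i\Omega,\quad D=-i\frac{d}{dy},\quad \kappa_j=\mu+j,\quad \rho_j=\sqrt{\kappa_j^2+\alpha^2},\quad W=\Omega-D+\alpha U,
\]
and work in the Hilbert space with orthonormal basis $E_j=e^{i\kappa_jy}$, $j\in\mathbb{Z}$. A mode grows if and only if $\im\Omega<0$. We have
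\begin{equation}
D-\alpha U=GDG^{-1},\qquad G=e^{2ia\alpha\sin y}. \tag{14}
\end{equation}
Hence $D-\alpha U$ is self-adjoint with simple eigenvalues $\kappa_j$, whatever $a$ and $\alpha$. For nonreal $\Omega$ the operator $W$ is invertible, and its inverse preserves smoothness.

The derivative along the flow of the wave is $\partial_t-\partial_y+U\partial_x=iW$. The linearization of (3) at (5) is therefore
\begin{equation}
iWu+u_2U_ye_1+\nabla p=Rr,\quad iWr+u_2URe_1=-Ru,\quad \dv u=0. \tag{15}
\end{equation}
We rewrite it in terms of the Lagrangian displacement $\eta$, in the manner of Frieman and Rotenberg [8].

\begin{proposition}
Let $\Omega$ be nonreal.

$(a)$ If $\alpha=0$, then (15) has only the zero solution.

$(b)$ If $\alpha\neq0$, the solutions of (15) correspond one-to-one to the solutions of
\begin{equation}
W^2\eta=M\eta+mU\eta_2e_2+\nabla p,\qquad \dv\eta=0, \tag{16}
\end{equation}
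and to the solutions of the scalar equation
\begin{equation}
DW^2D\chi+\alpha^2W^2\chi-\big(D^2-2m\alpha D+\alpha^2(\ell+mU)\big)\chi=0. \tag{17}
\end{equation}
\end{proposition}

\begin{proof}
$(a)$ Here $u_2$ is constant, so it vanishes if $\mu\notin\mathbb{Z}$. If $\mu\in\mathbb{Z}$, the mean values satisfy $\lambda\langle u\rangle=R\langle r\rangle$ and $\lambda\langle r\rangle=-R\langle u\rangle$. This system is skew-symmetric and $\re\lambda\neq0$, so again $u_2=0$. Multiplying (15) by $(u,r)$ now gives $\re\lambda\,(\|u\|^2+\|r\|^2)=0$.

$(b)$ Since $W$ is invertible, the first of the relations
\begin{equation}
u=iW\eta-\eta_2U_ye_1,\qquad r=-R(\eta+\eta_2Ue_1) \tag{18}
\end{equation}
is a one-to-one correspondence between $u$ and $\eta$. It gives $\dv u=iW\dv\eta$. For a periodic function $g(y)$ we have $iW(g\phi)=g\,iW\phi-g_y\phi$. It follows that the second relation in (18) is the unique solution of the second equation in (15). Using also $U_{yy}=-U$ and $Me_1=e_1+me_2$, we find
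\[
iWu+u_2U_ye_1=-W^2\eta-U\eta_2e_1,\qquad Rr=-M\eta-U\eta_2(e_1+me_2).
\]
Thus the first equation in (15) becomes (16). Divergence-free fields have the form $\eta=(D\chi,-\alpha\chi)$, and a field $(F_1,F_2)$ is a gradient if and only if $DF_1-\alpha F_2=0$. This turns (16) into (17).
\end{proof}

In the basis $E_j$ the operator in (17) has a symmetric five-diagonal matrix with entries
\begin{equation}
\begin{aligned}
P_{jj}&=\rho_j^2\big((\Omega-\kappa_j)^2+2a^2\alpha^2\big)-\kappa_j^2+2m\alpha\kappa_j-\ell\alpha^2,\\
P_{j,j+1}&=a\alpha(\kappa_j\kappa_{j+1}+\alpha^2)(2\Omega-\kappa_j-\kappa_{j+1})-ma\alpha^2,\\
P_{j,j+2}&=a^2\alpha^2(\kappa_j\kappa_{j+2}+\alpha^2).
\end{aligned} \tag{19}
\end{equation}

For the Rossby wave the linearization of (6) is
\begin{equation}
\partial_tq=(\partial_y-U\partial_x)(q+\psi)+m\psi_x. \tag{20}
\end{equation}
With $z=\Omega+m\alpha$, a normal mode satisfies $zq=(D+m\alpha-\alpha U)(q+\psi)$. For the Fourier coefficients of $\psi$ this is the three-diagonal system with matrix
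\begin{equation}
P_{jj}=z\rho_j^2-(\kappa_j+m\alpha)g_j,\quad P_{j,j\pm1}=a\alpha g_{j\pm1},\quad\text{where } g_j=\rho_j^2-1. \tag{21}
\end{equation}
If $\alpha=0$, it is diagonal and there is no growing mode.

The elimination of Section 2 applies to (19) with $d=4$ and to (21) with $d=3$. Both matrices represent ordinary differential operators with smooth coefficients and constant leading coefficient. Hence for $\alpha\neq0$ and nonreal $\Omega$ every nonzero null vector in $l_2$ gives a normal mode.

The next lemma removes the detuning in (11) by the choice of a real parameter $s$, which will determine the quasimomentum $\mu$.

\begin{lemma}
Let $A,A',B,B'$ be holomorphic in $(z,s,\alpha)$ near a real point $(z_0,s_0,0)$ and real for real arguments. Let $BB'=\alpha^{2\nu}b$, where $\nu\geq1$ is an integer and $b$ is holomorphic. Suppose that at this point
\[
A=A'=0,\qquad A_zA'_s-A_sA'_z\neq0,\qquad bA_zA'_z<0,
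\]
and let $\Gamma$ be the value of $|b/(A_zA'_z)|^{1/2}$ there. Then there are real $z(\alpha)=z_0+O(\alpha)$ and $s(\alpha)=s_0+O(\alpha)$ such that, for small $\alpha>0$ and $s=s(\alpha)$, equation (11) has a root
\begin{equation}
z=z(\alpha)-i\alpha^\nu(\Gamma+O(\alpha)). \tag{22}
\end{equation}
\end{lemma}

\begin{proof}
The implicit function theorem gives real analytic $z(\alpha)$, $s(\alpha)$ along which $A=A'=0$. Put $s=s(\alpha)$ and $z=z(\alpha)+\alpha^\nu\zeta$. Uniformly for bounded $\zeta$,
\[
\alpha^{-2\nu}(AA'-BB')=A_zA'_z(\zeta^2+\Gamma^2)+O(\alpha),
\]
where the derivatives are taken at $(z_0,s_0,0)$. By Rouch\'e's theorem there is a root $\zeta=-i\Gamma+O(\alpha)$.
\end{proof}

\section{On the Spectral Instability}

We begin with the principal case of Theorem 1. The two resonant modes are a long wave, whose wave vector is parallel to the mirror image of $k$ in the vertical, and a wave with wave vector close to $2k$.

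\begin{theorem}
If $m\neq0$, then for every $a>0$ and every small $\alpha>0$ the wave (5) has a normal mode satisfying (8).
\end{theorem}

\begin{proof}
Put $\mu=s\alpha$ in (19). Divide the row and the column with index $0$ by $\alpha$, and denote the new symmetric matrix again by $P$. Its entries are polynomials in $(\Omega,s,\alpha)$, and $P_{jk}$ is divisible by $\alpha^{|j-k|}$. At $\alpha=0$ it is diagonal, with
\begin{equation}
P_{00}=(1+s^2)\Omega^2-s^2+2ms-\ell,\qquad P_{jj}=j^2\big((\Omega-j)^2-1\big)\quad(j\neq0). \tag{23}
\end{equation}
Consider the point $\Omega=1$, $s=s_0:=(\ell-1)/(2m)$, $\alpha=0$. There $P_{00}=0$ and $P_{jj}=j^3(j-2)$ for $j\neq0$, so we may eliminate all modes except $0$ and $2$. For $\alpha=0$ we have $A=P_{00}$ and $A'=P_{22}$. At our point this gives
\begin{equation}
A=A'=0,\quad A_\Omega=2(1+s_0^2),\quad A_s=2m,\quad A'_\Omega=-8,\quad A'_s=0. \tag{24}
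\end{equation}

Now we compute the coupling. By symmetry $B=B'$. Since $(P^\circ)^{-1}$ is diagonal at $\alpha=0$, formula (10) gives
\[
B=P_{02}-\frac{P_{01}P_{12}}{P_{11}}+O(\alpha^3).
\]
By (19),
\[
P_{02}=2sa^2\alpha^2+O(\alpha^3),\quad
P_{01}=a\alpha\big(s(2\Omega-1)-m\big)+O(\alpha^2),\quad
P_{12}=2a\alpha(2\Omega-3)+O(\alpha^2).
\]
So $B/\alpha^2$ is holomorphic. At our point $P_{11}=-1$, and
\begin{equation}
B/\alpha^2=a^2\big(2s_0-2(s_0-m)\big)=2ma^2\neq0. \tag{25}
\end{equation}
By (24) and (25), Lemma 1 applies with $z=\Omega$, $\nu=2$ and
\[
\Gamma=\frac{|m|a^2}{2\sqrt{1+s_0^2}}=\frac{m^2a^2}{\sqrt{4m^2+(\ell-1)^2}}.
\]
Since $\lambda=i\Omega$, (22) gives (8).
\end{proof}

The coupling (25) vanishes when $m=0$, so the remaining cases of Theorem 1 need other resonances. The first is a long-wave shear instability, similar to that of the Kolmogorov flow [18].

\begin{proposition}
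If $m=\ell=0$, then the wave (5) is spectrally unstable for every $a>0$.
\end{proposition}

\begin{proof}
Put $\mu=0$ and $\Omega=\alpha\zeta$ in (19), with $\zeta$ bounded. At $\alpha=0$ the matrix is diagonal with entries $j^2(j^2-1)$, so we may eliminate the modes $|j|\geq2$. They are linked to the modes $\pm1$ by entries $O(\alpha)$ and to the mode $0$ by entries $O(\alpha^4)$. Hence the reduced matrix for $I=\{-1,0,1\}$ is
\[
\begin{pmatrix}
2\alpha\zeta+O(\alpha^2)&O(\alpha^3)&O(\alpha^2)\\
O(\alpha^3)&\alpha^4(\zeta^2+2a^2)+O(\alpha^8)&O(\alpha^3)\\
O(\alpha^2)&O(\alpha^3)&-2\alpha\zeta+O(\alpha^2)
\end{pmatrix}.
\]
Its determinant is $-4\alpha^6\big(\zeta^2(\zeta^2+2a^2)+O(\alpha)\big)$. By Rouch\'e's theorem it has a root $\zeta=-i\sqrt2a+O(\alpha)$.
\end{proof}

\begin{proposition}
If $m=0$ and $\ell=1$, then the wave (5) is spectrally unstable for every $a>0$.
\end{proposition}

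\begin{proof}
Equation (17) reads $D(W^2-1)D\chi+\alpha^2(W^2-1)\chi=0$. Take $\mu=2/3$, so that $D$ is invertible. Substitute $D\chi=G\phi$ and apply $G^{-1}D^{-1}$. By (14) we obtain
\begin{equation}
(S+\alpha^2FSF)\phi=0,\qquad S=(\Omega-D)^2-1,\quad F=(D+\alpha U)^{-1}. \tag{26}
\end{equation}
The operator $FSF$ is bounded and holomorphic in $(\Omega,\alpha)$ for small $\alpha$. Put $\Omega=\mu+\alpha^4\zeta$ with $\zeta$ bounded. Then $S=S_0+O(\alpha^4)$ as an operator from $H^1$ to $H^{-1}$, where $S_0E_j=(j^2-1)E_j$. For $j=\pm1$ we have $S_0E_j=0$ and, in $H^1$,
\[
FE_j=\frac{E_j}{\kappa_j}+\alpha f_j+O(\alpha^2),\qquad
f_j=-\frac{a}{\kappa_j}\Big(\frac{E_{j-1}}{\kappa_{j-1}}+\frac{E_{j+1}}{\kappa_{j+1}}\Big).
\]
Therefore, for $j,k=\pm1$,
\[
FSFE_j=O(\alpha),\qquad (FSFE_j,E_k)=\alpha^2(S_0f_j,f_k)+O(\alpha^3).
\]
The matrix of (26) is symmetric, so the modes $\pm1$ are linked to the others by a row and a column of size $O(\alpha^3)$. Eliminating the other modes changes the remaining block by $O(\alpha^6)$. The reduced matrix for $I=\{1,-1\}$ is thus
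\[
\alpha^4\begin{pmatrix}a^2v_+-2\zeta&-a^2v_0\\ -a^2v_0&a^2v_-+2\zeta\end{pmatrix}+O(\alpha^5),\quad
v_\pm=\frac{1}{\kappa_{\pm1}^2}\Big(\frac{3}{\kappa_{\pm2}^2}-\frac1{\kappa_0^2}\Big),\quad
v_0=\frac1{\kappa_{-1}\kappa_0^2\kappa_1}.
\]
The determinant of the leading matrix is quadratic in $\zeta$, and its roots are nonreal if $|v_++v_-|<2|v_0|$. For $\mu=2/3$ we have $v_+=-1053/1600$, $v_-=-81/16$ and $v_0=-81/20$, so this inequality holds. Rouch\'e's theorem gives a root with $\im\zeta<0$ for small $\alpha>0$.
\end{proof}

\textbf{The proof of Theorem 1.} If $m\neq0$, apply Theorem 5. Let $m=0$. By (4) the hypothesis then gives $fN(N-f)=0$. If $fN=0$, then $\ell=\det M=0$ and Proposition 2 applies. If $N=f$, then $\ell=1$ and Proposition 3 applies. \ \rule{0.5em}{0.5em}\medskip

\textbf{The proof of Theorem 3.} In (21) put $\mu=-m\alpha+s\alpha^2$ and divide the row with index $0$ by $\alpha^2$. Since $\rho_0^2$ is divisible by $\alpha^2$ and $g_{\pm1}=\pm2\mu+\rho_0^2$ is divisible by $\alpha$, all entries remain polynomials in $(z,s,\alpha)$. At $\alpha=0$ all off-diagonal entries outside row $0$ vanish, and
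\[
P_{00}=(1+m^2)z+s,\qquad P_{jj}=j(zj-j^2+1)\quad(j\neq0).
\]
Take $z_0=n-1/n$ and $s_0=-(1+m^2)z_0$. At $(z_0,s_0,0)$ we have $P_{00}=0$ and
\begin{equation}
P_{jj}=j(n-j)(j+1/n)\qquad(j\neq0). \tag{27}
\end{equation}
Hence we may eliminate all modes except $0$ and $n$. For $\alpha=0$ we have $A=P_{00}$ and $A'=P_{nn}$, so at our point
\begin{equation}
A=A'=0,\quad A_z=1+m^2,\quad A_s=1,\quad A'_z=n^2,\quad A'_s=0. \tag{28}
\end{equation}

The matrix $P^\circ$ splits into the three blocks $j<0$, $0<j<n$ and $j>n$. Let $\Delta_n$ be the determinant of the middle block. Cramer's rule for the corner entries of its inverse gives
\[
B=\frac{(-1)^{n-1}}{\Delta_n}\prod_{j=0}^{n-1}P_{j,j+1},\qquad
B'=\frac{(-1)^{n-1}}{\Delta_n}\prod_{j=0}^{n-1}P_{j+1,j},
\]
and therefore
\begin{equation}
BB'=g_0g_n\Big(\frac{a^n\alpha^{n-1}g_1g_2\cdots g_{n-1}}{\Delta_n}\Big)^2. \tag{29}
\end{equation}
At our point $g_0g_n=-(n^2-1)<0$, and by (27)
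\[
\frac{g_2\cdots g_{n-1}}{\Delta_n}=\frac1{z_0}\prod_{j=2}^{n-1}\frac{j^2-1}{j(n-j)(j+1/n)}
=\frac{n^2}{2(n^2-1)}\prod_{j=2}^{n-1}\frac1{j+1/n}.
\]
It remains to consider $g_1$. If $m\neq0$, then $g_1=\alpha(-2m+O(\alpha))$. If $m=0$, then $g_1=\alpha^2(1+2s+s^2\alpha^2)$, and $|1+2s_0|=2n-1-2/n>0$. By (28) and (29), Lemma 1 applies with $\nu=n$ in the first case and $\nu=n+1$ in the second. Since $\lambda=i(z-m\alpha)$, (22) gives (9). \ \rule{0.5em}{0.5em}

\section{On the Stable Waves}

In this section $m=0$, $\varepsilon=\ell-1$ is small and nonzero, and $a\leq\varepsilon^2$. We show that the detuning now always dominates the coupling. By Proposition 1$(a)$ and complex conjugation it is enough to consider $\alpha>0$. Here $\alpha$ need not be small, and all constants in $O(\cdot)$ are absolute.

Let $\Pi$ be the orthogonal projection onto the divergence-free fields. These have the orthonormal basis $\mathbf{n}_jE_j$, where $\mathbf{n}_j=\pm(\kappa_j,-\alpha)/\rho_j$. Choose the signs so that the angle $\theta_j$ between $\mathbf{n}_j$ and $\mathbf{n}_{j+1}$ lies in $[0,\pi/2]$. Let $h$ be the diagonal operator with entries $h_j=\alpha/\rho_j\in(0,1]$. Then
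\begin{equation}
\alpha(1-\cos\theta_j)\leq\alpha\sin\theta_j=h_jh_{j+1},\qquad \Pi(\eta_2e_2)=h^2\eta. \tag{30}
\end{equation}
Put $T=\Pi(D-\alpha U)\Pi$ and $Z=\alpha(1-\Pi)U\Pi$. The operator $T$ is a self-adjoint Jacobi matrix with $T_{jj}=\kappa_j$ and $T_{j,j+1}=-a\alpha\cos\theta_j$. By (30) the nonzero entries of $Z$ have modulus $ah_jh_{j\pm1}$, so $\|Z\eta\|\leq2a\|h\eta\|$. Since $\Pi W^2\Pi=(\Omega-T)^2+Z^*Z$, equation (16) becomes
\begin{equation}
\big((\Omega-T)^2-1\big)\eta=V\eta,\qquad V=\varepsilon h^2-Z^*Z,\qquad \|V\eta\|\leq2|\varepsilon|\,\|h\eta\|. \tag{31}
\end{equation}

\begin{lemma}
The operator $T$ has an orthonormal basis of eigenvectors $\varphi_j$, $j\in\mathbb{Z}$, with eigenvalues $t_j$ such that, with $\gamma_j=\|h\varphi_j\|^2\in(0,1]$,
\begin{equation}
t_j=\kappa_j+O(a\gamma_j),\qquad (h^2\varphi_j,\varphi_k)=O\big(a\sqrt{\gamma_j\gamma_k}\big)\quad(j\neq k). \tag{32}
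\end{equation}
\end{lemma}

\begin{proof}
Write $T=J+Y$, where $J_{jj}=\kappa_j$ and $J_{j,j\pm1}=-a\alpha$. By (14) the eigenvalues of $J$ are the $\kappa_j$. By (30),
\[
|(Y\eta,\xi)|\leq2a\|h\eta\|\,\|h\xi\|.
\]
In particular $\|Y\|\leq2a$, so the spectrum of $T$ consists of one simple eigenvalue $t_j$ within $2a$ of each $\kappa_j$. Let $\xi$ be the projection of $\varphi_j$ onto $\ker(J-\kappa_j)$. From $(t_j-J)\varphi_j=Y\varphi_j$ we get
\[
\|\varphi_j-\xi\|\leq2\|Y\varphi_j\|\leq4a\sqrt{\gamma_j},\qquad
(t_j-\kappa_j)\|\xi\|^2=(Y\varphi_j,\xi).
\]
Thus $\|\xi\|\geq1/2$ and $\|h\xi\|\leq2\sqrt{\gamma_j}$, and the first formula in (32) follows.

Since $|\rho_j-\rho_{j+1}|\leq1$, we have
\[
\alpha|h_j^2-h_{j+1}^2|\leq h_jh_{j+1}(h_j+h_{j+1})\leq2h_jh_{j+1}.
\]
Hence $|([T,h^2]\eta,\xi)|\leq4a\|h\eta\|\,\|h\xi\|$ for all $\eta,\xi$. Taking $\eta=\varphi_j$, $\xi=\varphi_k$ and using $|t_j-t_k|\geq1/2$ gives the second formula.
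\end{proof}

\textbf{The proof of Theorem 2.} Suppose that (31) holds with nonreal $\Omega$ and $\|\eta\|=1$. Then $|(\Omega-t_j)^2-1|\leq2|\varepsilon|$ for some $j$. After adding an integer to $\mu$ we may therefore assume that $\Omega=\mu+O(\varepsilon)$. It follows that $|(\Omega-t_j)^2-1|\geq(1+j^2)/2$ for $j\neq\pm1$.

Write $\eta=c_+\varphi_1+c_-\varphi_{-1}+\xi$ with $\xi\perp\varphi_{\pm1}$, and put $\gamma=\gamma_1+\gamma_{-1}>0$. By (31), $\|\xi\|+\|(T-\mu)\xi\|=O(\varepsilon)\|h\eta\|$. Also $\|h\eta\|\leq\sqrt\gamma+\|\xi\|$. Hence
\begin{equation}
\|h\eta\|\leq2\sqrt\gamma,\qquad \|\xi\|+\|(T-\mu)\xi\|=O(\varepsilon\sqrt\gamma). \tag{33}
\end{equation}
Multiply (31) by $\eta$ and take the imaginary part. Since $\im\Omega\neq0$, we get $\re\Omega=(T\eta,\eta)$. With (32) and (33) this yields $|c_+|^2-|c_-|^2=O(\varepsilon)$, so $|c_\pm|^2=1/2+O(\varepsilon)$.

Now multiply (31) by $\varphi_{\pm1}$ and divide by $c_\pm$. Using (32), (33), the bound for $Z$ and $a\leq\varepsilon^2$, we obtain
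\[
(\Omega-t_{\pm1})^2=1+\varepsilon\gamma_{\pm1}+O(\varepsilon^2\gamma).
\]
Both $t_1-\Omega$ and $\Omega-t_{-1}$ are close to $1$. Taking square roots and adding, we find
\[
t_1-t_{-1}=2+\tfrac12\varepsilon\gamma+O(\varepsilon^2\gamma).
\]
But (32) gives $t_1-t_{-1}=2+O(\varepsilon^2\gamma)$. For small $\varepsilon\neq0$ this is a contradiction.

Finally, let $k_1=0$. Then the wave is a horizontal circularly polarized flow with $\vartheta=0$, and a rotation about the vertical only shifts its phase. Such a rotation makes any three-dimensional normal mode independent of $x_2$, so the last assertion follows from the first. \ \rule{0.5em}{0.5em}

\section{On the Nonlinear Instability}

Let the wave (5) or (6) have a growing normal mode with wave number $\alpha_0$. We have seen that $\alpha_0\neq0$. Write $w=(u,r)$ in the first case and $w=q$ in the second. The perturbation satisfies
\begin{equation}
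\partial_tw=Lw+Q(w,w),\qquad L=L_0+K,\quad L_0=\partial_y-U\partial_x. \tag{34}
\end{equation}
For the wave (5), elimination of the pressure gives
\[
Kw=\big(-u_2U_ye_1+2\nabla\Delta^{-1}(U_y\partial_xu_2)+\Pi Rr,\ -u_2URe_1-Ru\big),
\]
\[
Q(w,\widetilde w)=-\big(\Pi(u\cdot\nabla\widetilde u),\ u\cdot\nabla\widetilde r\big).
\]
For the wave (6), by (20), $Kq=(L_0+m\partial_x)\Delta^{-1}q$ and $Q(q,\widetilde q)=-u\cdot\nabla\widetilde q$. Here $\Delta^{-1}$ is taken to vanish on constants, and $\Pi=1-\nabla\Delta^{-1}\dv$.

In the first case we let $L$ act on all fields, divergence-free or not. The velocity part of $Lw$ has divergence $L_0\dv u$. Hence $e^{tL}$ preserves the condition $\dv u=0$, and eigenfunctions with $\re\lambda\neq0$ satisfy it automatically.

On the periodic factors $\phi$ in (7) with $\alpha=\alpha_0$, the operator $L$ is $d/dy$ plus a bounded operator that is norm continuous in $\mu$. It has compact resolvent, so the unstable eigenvalue persists under a small change of $\mu$. We may thus assume that $\mu$ is rational, with denominator $d$. Let $\mathbb{T}$ be the torus with periods $2\pi/|\alpha_0|$ in $x$ and $2\pi d$ in $y$. On $\mathbb{T}$ the operator $L_0$ is skew-adjoint, while $K$ is bounded in every $H^s$ and commutes with $\partial_x$. Let $\Lambda$ be the supremum of the real parts of the eigenvalues of $L$ on $\mathbb{T}$. Then $0<\Lambda\leq\|K\|$.

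We must exclude the possibility that short waves grow faster than every eigenfunction.

\begin{theorem}
For every $\Lambda'>\Lambda$ and every integer $s\geq0$ there is a constant $C$ such that
\begin{equation}
\|e^{tL}w\|_s\leq Ce^{\Lambda't}\|w\|_s\qquad(t\geq0). \tag{35}
\end{equation}
\end{theorem}

\begin{proof}
Restrict $L$ to the functions $e^{i\alpha x}w(y)$, where $\alpha\in\alpha_0\mathbb{Z}$. All constants below are independent of $\alpha$. By (14), $L_0$ is unitarily equivalent to $d/dy$ on this subspace. Hence $X(\lambda)=(\lambda-L_0)^{-1}K$ satisfies
\[
\|X(\lambda)\|_{HS}^2\leq4\|K\|^2\sum_{j\in\mathbb{Z}}|\lambda-ij/d|^{-2}\leq\frac{C}{\re\lambda}\qquad(\re\lambda\geq\Lambda).
\]
The function $\mathcal{D}(\lambda)=\det_2(1-X(\lambda))$ is holomorphic in $\re\lambda>\Lambda$, and it has no zeros there by the definition of $\Lambda$. By (12) it is bounded there by a constant $C_1$. Moreover $|\mathcal{D}|\geq1/2$ for $\re\lambda\geq C_2$, if $C_2$ is large.

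Apply Harnack's inequality to the positive harmonic function $\ln(2C_1/|\mathcal{D}|)$ at the points $\lambda$ and $\lambda+C_2$. It gives $|\mathcal{D}(\lambda)|\geq c>0$ for $\re\lambda\geq\Lambda'$. By (12), the resolvent
\[
(\lambda-L)^{-1}=(1-X(\lambda))^{-1}(\lambda-L_0)^{-1}
\]
is bounded on this half-plane, uniformly in $\alpha$. The Gearhart-Pr\"uss theorem in $L_2(\mathbb{T})$ gives (35) for $s=0$.

Since $\partial_y=L+U\partial_x-K$, the norm $\|w\|_{s+1}$ is equivalent to $\|Lw\|_s+\|\partial_xw\|_s+\|w\|_s$. Both $L$ and $\partial_x$ commute with $e^{tL}$, so (35) follows for all $s$ by induction.
\end{proof}

\textbf{The proof of Theorem 4.} We use the method of Grenier [10]. Choose an eigenvalue $\lambda$ with $\sigma=\re\lambda>\Lambda/2$, and then $\Lambda'\in(\Lambda,2\sigma)$. The eigenfunction may be taken in the form (7). It is smooth and has $\alpha\neq0$. Its velocity is not zero; for the wave (5) this follows from (18). Let $w_1(t)$ be the real part of this normal mode. Its velocity has zero mean in $x$ and $L_2$ norm $c_0e^{\sigma t}$, with $c_0>0$. Define
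\[
w_n(t)=\int_0^te^{(t-\tau)L}\sum_{j=1}^{n-1}Q\big(w_j(\tau),w_{n-j}(\tau)\big)\,d\tau\qquad(n\geq2).
\]
Since $n\sigma>\Lambda'$ for $n\geq2$, (13) and (35) give by induction $\|w_n(t)\|_s\leq C_{n,s}e^{n\sigma t}$ for all $n$ and $s$.

Put $\epsilon(t)=\delta e^{\sigma t}$ and $\widehat w=\sum_{n=1}^{n_0}\delta^nw_n$. While $\epsilon(t)\leq1$, the function $\widehat w$ satisfies (34) up to an error of $H^3$ norm at most $C\epsilon(t)^{n_0+1}$. Let $w$ be the solution of (34) with $w(0)=\delta w_1(0)$, and let $\xi=w-\widehat w$. Then $\xi(0)=0$, and by (13)
\[
\frac{d}{dt}\|\xi\|_3\leq C_0\big(1+\|\widehat w\|_4+\|\xi\|_3\big)\|\xi\|_3+C\epsilon(t)^{n_0+1},
\]
where $C_0$ does not depend on $n_0$ or $\delta$. Fix $n_0$ with $(n_0+1)\sigma>3C_0$. As long as $\|\widehat w\|_4\leq1$ and $\|\xi\|_3\leq1$, Gronwall's inequality gives $\|\xi\|_3\leq C\epsilon(t)^{n_0+1}$.

Hence, if $\epsilon_*>0$ is small enough, independently of $\delta$, both bounds persist and $w$ stays smooth up to the time $T_\delta=\sigma^{-1}\ln(\epsilon_*/\delta)$. At that time $\|w-\delta w_1\|_0\leq C\epsilon_*^2$. The wave itself is independent of $x$. Therefore the velocity minus its mean in $x$ has norm at least $c_0\epsilon_*-C\epsilon_*^2$, which exceeds $c_0\epsilon_*/2$ for small $\epsilon_*$. This is the property required in Definition 2. \ \rule{0.5em}{0.5em}\medskip

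\textbf{The proof of Corollary 1.} Apply Theorems 1, 3 and 4. By (18), the growing modes of (5) have $r$ in the range of $R$, as does the wave. By (3), the component of $r$ in $\ker R$ is only transported, so it stays zero. Thus our solutions have $v_2=0$ if $f=0$, and $\vartheta=0$ if $N=0$. They solve the two-dimensional Boussinesq system and the rotating Euler equations respectively. \ \rule{0.5em}{0.5em}

\end{document}
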